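# Fully Compressed Pattern Matching in O((n+m) log log M) Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A text and a pattern are given by straight-line programs with n and m rules, and the pattern has length M. Lifshits showed how to compute a representation of all occurrences in O(n²m) time, and Jeż improved this to O((n+m) log M). We give a Monte Carlo algorithm running in O((n+m) log log M) time. Since M can be exponential in m, this lowers the worst-case bound for inputs with r rules from O(r²) to O(r log r). We also compute all periods of a compressed string in O(m log log M) time.

## 1. Introduction

A *straight-line program* (SLP) is an acyclic grammar in which each nonterminal has one rule, either X → a or X → YZ. We identify a nonterminal with the string it derives. In *fully compressed pattern matching*, the input is an SLP with n rules for a text T of length N and an SLP with m rules for a pattern P of length M. The task is to find the occurrences of P in T.

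Strings are indexed from 0, and an occurrence is identified with its starting position. An occurrence s of a string W in X = YZ *crosses* (the cut) if s < |Y| < s + |W|.

The *occurrence table* lists, for each text rule X → YZ, the distances |Y| − s of the crossing occurrences s of P. Each list is an arithmetic progression, so the table consists of O(n) numbers. It is essentially the top row of Lifshits's AP-table [11].

Every occurrence in YZ lies in Y, lies in Z, or crosses. So the table lets us decide whether P occurs, count the occurrences, find the first one, or test a given position. Each task takes O(n) operations on integers of size at most N.

### Previous results

| Authors | Time |
|---|---|
| Karpinski, Rytter and Shinohara [9] | polynomial |
| Miyazaki, Shinohara and Takeda [13] | O(n²m²) |
| Lifshits [11] | O(n²m) |
| Jeż [7] | O((n+m) log M) |
| **This paper (Monte Carlo)** | **O((n+m) log log M)** |

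Ganardi and Gawrychowski [4] cite Jeż's algorithm as the fastest known, and it is also the latest bound in Lohrey's account of September 2026 [12]. I know of no faster randomized algorithm. Fingerprints were applied to this problem by Gąsieniec et al. [5], with a larger running time.

Linear time is known for two restricted problems: O(n+M) for an uncompressed pattern [4], and O(n+m) when both strings are LZW-compressed [6].

### New results

We use Jeż's model. Letters are positive integers bounded by a polynomial in n+m, and arithmetic on O(log((n+m)M))-bit integers takes constant time. In addition, we draw O(1) random words. Throughout, log log M stands for L = ⌈log₂ log₂(M+4)⌉.

**Theorem 1.** For every fixed ε > 0, the occurrence table can be computed in O((n+m) log log M) worst-case time, with error probability at most ε. The algorithm spends O(m log log M) time on the pattern and then O(log log M) time on each text rule.

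If a sufficiently large prime with O(log((n+m)M)) bits is supplied, as is usual for Karp–Rabin fingerprints, the error probability is at most ((n+m)M)^(−γ) for any fixed γ.

The error probability refers to the whole table. Since M ≤ 2^m, the running time is O((n+m) log(m+1)). To my knowledge, this is the first bound that is subquadratic in the number of rules for all inputs. Jeż's bound remains the best deterministic one.

**Theorem 2.** Given an SLP with m rules for a string of length M, all its periods can be computed, as a union of O(log M) arithmetic progressions, in O(m log log M) time. The error guarantees are those of Theorem 1.

Lifshits's bound for this problem is O(m³ log M). Running his reduction with Jeż's algorithm gives O(m log² M).

### Method

We choose O(log M) prefixes W₀, W₁, …, W_K of P, each of which is both a prefix and a suffix of the next. For each nonterminal and each level j, we record where the first and last occurrences of W_j lie.

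The main observation concerns a rule X → YZ. Only O(1) levels of X need individual computation. The other levels form O(1) intervals, and on each interval the records are copied from Y, copied from Z, or given by a single formula. A persistent binary tree over the levels performs these interval operations in O(log log M) time.

The chain of prefixes is a variant of the iterated complete returns, or *privileged words*, of Kellendonk, Lenz and Savinien [10] (see also [14]). Our variant skips periodic stretches. We also use Karp–Rabin fingerprints [8], path copying [1], and Rytter's grammar factorization [15].

## 2. Preliminaries

### Runs

Let W have length w and smallest period p. A *run* of W in a string is a maximal sequence of occurrences s, s+p, …, s+tp, where t ≥ 0. The following facts are classical. Part (b) is the Basic Lemma of [11].

**Lemma 1.**

(a) The gap g between two consecutive occurrences of W satisfies g = p or g > max(p, w−p).

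(b) The occurrences of W crossing a given cut form an arithmetic progression.

*Proof.* (a) Either g ≥ w or g is a period of W, so g ≥ p. Suppose p < g ≤ w−p. The two copies of W then overlap in at least p letters, so their union has period p. This gives an occurrence p positions after the first one, contradicting consecutiveness.

(b) Two adjacent gaps between crossing occurrences sum to less than w. If either differed from p, their sum would exceed (w−p)+p. So if there are at least three crossing occurrences, all gaps equal p. ∎

Thus the runs partition the sorted list of occurrences into consecutive groups.

### Fingerprints

Let x be an indeterminate. For a string S, put

H(S) = Σᵢ S[i]xⁱ and φ(S) = (|S|, x^|S|, H(S)).

The triples (i, xⁱ, z), with i ∈ ℤ and z ∈ ℚ(x), form a group under

(i, xⁱ, z)(j, xʲ, z′) = (i+j, x^(i+j), z + xⁱz′),

and φ(SS′) = φ(S)φ(S′). Any two of these three fingerprints therefore determine the third in O(1) field operations. If |R| = p, then

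H(Rᵗ) = H(R) · (x^(tp) − 1)/(x^p − 1).  (1)

Until Section 8, we count each operation in ℚ(x) as one step, so the algorithm is deterministic and exact. Section 8 replaces these operations by modular arithmetic.

We never exponentiate. Whenever we need xⁱ, the integer i has been obtained by O(1) additions and subtractions from lengths of known fingerprints. The corresponding multiplications and divisions give xⁱ.

### Bounding the lengths

We assume that every pattern nonterminal is used in deriving P, and so has length at most M. We may also assume that every text nonterminal has length at most 2nM, by the following reduction.

Compute min(|X|, M) for all X. Put pre(X) = X for a letter. For X → YZ, put pre(X) = pre(Y) if |Y| ≥ M, and pre(X) = Y·pre(Z) otherwise. By induction, pre(X) is a prefix of X whose length lies between min(|X|, M) and nM. Define suf(X) symmetrically.

The table entry of X → YZ equals that of the new rule X′ → suf(Y)pre(Z). We keep only the original rules of length less than M and the new rules, of which there are O(1) per original rule. All positions now fit in O(1) words.

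## 3. A chain of prefixes

Set W₀ = P[0..1). Given W_j, let w_j be its length, let p_j be its smallest period, and put R_j = P[0..p_j). A *j-run* is a run of W_j. Write the first j-run of P as

0, p_j, 2p_j, …, d_j.

If P has a second j-run, let g_j be its first element and set

W_{j+1} = P[0..g_j + w_j).

Otherwise stop, and set K = j.

For example, P = abaababaabaab gives the chain a, aba, abaaba, abaababaaba.

**Lemma 2.**

(a) For j < K, the string W_j is a prefix and a suffix of W_{j+1}. Its occurrences in W_{j+1} are exactly 0, p_j, …, d_j and g_j, and g_j − d_j > max(p_j, w_j − p_j).

(b) For j < K, we have p_{j+1} = g_j = w_{j+1} − w_j.

(c) K ≤ log_{3/2} M, and at most three occurrences of any W_j cross a given cut.

(d) For 2 ≤ j ≤ K, we have p_j > w_{j−2}.

*Proof.* Part (a) follows from the definition and Lemma 1(a).

(b) By (a), g_j is a period of W_{j+1}. Suppose π < g_j is another period. Then W_j occurs at π, so π ≤ d_j. Shifting the consecutive occurrences d_j and g_j left by π gives two occurrences of W_j. They are again consecutive, because an occurrence between them could be shifted back. Both belong to the first run. Hence g_j − d_j = p_j, contradicting (a).

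(c) By (a), g_j > w_j/2. Hence w_{j+1} > 3w_j/2, which bounds K. Also w_{j+1} = g_j + w_j < 3p_{j+1}, and w₀ = p₀ = 1. So distinct occurrences of any W_j are more than w_j/3 apart.

(d) By (a) and (b), p_j = g_{j−1} > w_{j−1} − p_{j−1} = w_{j−2}. ∎

In particular, W_j is a prefix and a suffix of W_k whenever j ≤ k.

For an integer a ≥ 1, let lev(a) be the largest j with w_j ≤ a. Binary search finds it in O(L) time.

For a string X, let h(X) be the largest j such that W_j occurs in X, or −1 if there is none. By Lemma 2(a),

if j < h(X), then X has at least two j-runs.  (2)

The *chain data* are the fingerprints of W_j, R_j and P[0..d_j) for all j. Sections 4 and 5 assume that they are known. Section 6 computes them.

## 4. Summaries

For a string X and a level j, define two records. Both are empty if W_j does not occur in X.

- head_j(X) contains the first and last elements of the first j-run of X, and the first element of the second j-run if there is one.
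- tail_j(X) contains the first and last elements of the last j-run of X.

A position s is always stored as the fingerprint φ(X[0..s)). The *summary* of X consists of φ(X), h(X), and the two arrays head(X) and tail(X), indexed by level.

We allow two abbreviated entries, whose meaning depends on their index j.

- START(s) in a head array means (s, s+d_j, s+p_{j+1}). It is used only when W_{j+1} occurs at s.
- END(t) in a tail array means (t−w_j, t−w_j). It is used only when W_j occurs at t−w_j.

Each is decoded in O(1) time, by multiplying the stored fingerprint on the right by chain data or their inverses.

To *shift* an entry by a group element α is to multiply its stored fingerprints on the left by α. Shifting by φ(Y) turns positions of Z into positions of YZ. Shifting commutes with decoding.

**Lemma 3.** Arrays of length O(log M) can be represented so that each of the following operations takes O(L) time and leaves its arguments unchanged:

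1. Read an entry.
2. Create an array with the same stored entry at every index.
3. Shift all entries by a given group element.
4. Form the array that agrees with one given array below a given index, and with another from that index on.
5. Find the last index satisfying a predicate. The predicate must hold on an initial segment of the indices and be computable in O(1) time from an index and its entry.

*Proof.* Fix a common length 2^D > log_{3/2} M with D = O(L). Unused entries are empty.

An array is a pair (α, ν), denoting the contents of a node ν shifted by α. A leaf holds one entry. An internal node holds two arrays of half the length, together with a copy of its own first entry. Nodes are shared and never modified.

If ν holds (α₁, ν₁) and (α₂, ν₂), then the halves of (α, ν) are (αα₁, ν₁) and (αα₂, ν₂). So in O(1) time we can shift an array, read its first entry, split it into halves, or join two arrays of equal length.

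Operation 1 follows one root-to-leaf path. Operation 2 joins an array with itself D times. Operation 3 is immediate. Operation 4 splits both arguments, recurses into the half containing the given index, reuses the other half, and joins. Operation 5 descends from the root, testing the first entry of the right half at each step. ∎

A summary gives the fingerprints of the prefixes and suffixes that matter for matching.

**Lemma 4.** There are procedures Suf(S,a) and Pre(S,a), taking the summary of S and an integer 1 ≤ a ≤ |S|, with the following properties. Each either fails or returns the correct fingerprint of the length-a suffix, respectively prefix, of S.

(a) Suf does not fail if that suffix is a prefix of P.

(b) Pre does not fail if that prefix is a proper suffix of some W_k.

With i = lev(a), Suf reads only the entry tail_i(S), and Pre reads only head_i(S). Given i and that entry, each takes O(1) time. Each therefore takes O(L) time in total.

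*Proof.* (a) Put s = |S| − a. The procedure fails unless s belongs to the last i-run of S. If it does, let e be the last element of that run, and put t = (e−s)/p_i. Then

S[s..|S|) = R_iᵗ S[e..|S|).

Its fingerprint follows from (1), using x^(tp_i) = x^e/x^s.

Suppose the suffix equals P[0..a). Either i = K or a < w_{i+1}. In both cases, the occurrences of W_i in P[0..a) form a single run starting at 0. So all occurrences in S from s onward belong to one run, and the procedure succeeds.

(b) The procedure fails unless a − w_i is the first element of the first or second i-run of S. If it is, the procedure returns φ(S[0..a−w_i))φ(W_i).

Suppose S[0..a) is a proper suffix of W_k. Then i < k, and S[0..a) is a suffix of W_{i+1}. By Lemma 2(a), its occurrences of W_i consist of a possibly empty progression with difference p_i, followed by a − w_i. If the progression is nonempty, the last gap exceeds p_i. So a − w_i starts the first or second i-run of S. ∎

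## 5. Concatenating summaries

Throughout this section, X = YZ and the summaries of Y and Z are given.

### One level

**Lemma 5.** For any k ≤ K, the crossing occurrences s of W_k, with their fingerprints φ(X[0..s)), can be found in O(L) time.

*Proof.* We first show how to test a candidate s. Put a = |Y| − s and b = w_k − a. Reject unless 1 ≤ a ≤ |Y| and 1 ≤ b ≤ |Z|. Accept if both calls below succeed and

Suf(Y,a) · Pre(Z,b) = φ(W_k).  (3)

By Lemma 4, this test accepts exactly the crossing occurrences. It also gives φ(X[0..s)) = φ(Y) · Suf(Y,a)⁻¹.

The letter W₀ never crosses. For k ≥ 1, we test at most eight candidates:

- **Type 1:** s = |Y| + f + w_i − w_k, where i ∈ {k−2, k−1}, i ≥ 0, and f starts the first or second i-run of Z.
- **Type 2:** s = e + tp_{k−1} − d_{k−1}, where t ∈ {0,1,2,3} and e is the last occurrence of W_{k−1} in Y.

Let s be a crossing occurrence, with a and b as above. If lev(b) ≥ k−2, the proof of Lemma 4(b) shows that s has type 1.

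Otherwise k ≥ 3 and b < w_{k−2} < p_k. Hence a > w_k − p_k = w_{k−1}, so the copy of W_{k−1} at s lies in Y. By Lemma 2(a), e is one of the occurrences

s, s+p_{k−1}, …, s+d_{k−1}.

The members of this list after e do not lie in Y. They do not lie in Z either, since b < w_{k−1}. They therefore cross, and by Lemma 2(c) there are at most three of them. Thus s has type 2. ∎

Consider the last j-run of Y, the crossing occurrences of W_j, and the first j-run of Z. Any of these may be absent. Together they form a consecutive part of the list of occurrences in X.

Joining neighbouring pieces whose gap is p_j gives O(1) complete j-runs of X. We call them the *central j-runs*. All other j-runs of X are unchanged runs of Y or Z.

**Lemma 6.** For any j, the endpoints of the central j-runs and the records head_j(X) and tail_j(X) can be computed in O(L) time.

*Proof.* The central runs are determined by tail_j(Y), head_j(Z) and Lemma 5.

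If Y has at least two j-runs, then head_j(X) = head_j(Y). Otherwise the runs of X begin with the central runs, followed by the second run of Z if it exists. The start of that run is stored in head_j(Z).

If Z has at least two j-runs, then tail_j(X) is tail_j(Z), shifted by φ(Y). Otherwise the last run of X, if any, is the last central run. ∎

### All levels

Put u = h(Y), v = h(Z) and j₀ = min(u,v) + 3.

**Lemma 7.**

(a) Suppose W_k crosses at s. If u < j ≤ k, then W_j crosses at s. If v < j ≤ k, then W_j crosses at s + w_k − w_j.

(b) If j ≥ j₀, then W_j has at most one crossing occurrence.

*Proof.* (a) The prefix copy of W_j starts in Y, and it cannot lie in Y when j > u. The suffix copy ends in Z, and it cannot lie in Z when j > v.

(b) Note that j ≥ 2. Suppose s < s′ both cross. By Lemma 2(d), s′ − s ≥ p_j > w_{j−2}.

The copy of W_{j−2} starting at s ends before s′ < |Y|, so it lies in Y. The copy of W_{j−2} ending at s′ + w_j starts after s + w_j > |Y|, so it lies in Z. Hence min(u,v) ≥ j−2, contradicting j ≥ j₀. ∎

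Define a level c as follows. If j₀ ≤ K and W_{j₀} crosses, let c be the largest level such that W_c crosses. Otherwise put c = j₀ − 1. By Lemma 7(a),

for j₀ ≤ k ≤ K, W_k crosses if and only if k ≤ c.  (4)

In particular, no level above c has a crossing occurrence.

**Lemma 8.** The level c can be computed in O(L) time.

*Proof.* If j₀ > K, we are done. Otherwise apply Lemma 5 at level j₀. If nothing crosses, we are again done. So let s₀ be the unique crossing occurrence of W_{j₀}, and consider a level k with j₀ ≤ k ≤ K.

*Case u ≤ v.* By Lemma 7, W_k can cross only at s₀. So a = |Y| − s₀ is independent of k, and we already know Suf(Y,a). Since W_{u+1} does not occur in Y,

a < w_{u+1} ≤ w_{k−2} < p_k = w_k − w_{k−1}.

Therefore b = w_k − a satisfies lev(b) = k−1. Test (3) now decides whether W_k crosses in O(1) time, given head_{k−1}(Z). By (4), one search in the head array of Z (operation 5 of Lemma 3) finds c. In that search, the predicate is declared true at indices below j₀−1 and false at indices K and above.

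*Case v < u.* By Lemma 7, a crossing occurrence of W_k must end at s₀ + w_{j₀}. So b = s₀ + w_{j₀} − |Y| is independent of k, and we know Pre(Z,b). Since W_{v+1} does not occur in Z, we have b < w_{v+1} ≤ w_{k−2} < p_k. Hence a = w_k − b satisfies lev(a) = k−1. Test (3) takes O(1) time given tail_{k−1}(Y), and one search in the tail array of Y finds c. ∎

**Proposition 9.** The summary of YZ can be computed from the summaries of Y and Z in O(L) time.

*Proof.* Compute c. If c ≥ j₀, find the crossing occurrence s of W_c by Lemma 5. We claim that the following entries are correct. The two middle ranges are empty unless c > j₀, so s is defined whenever it is used.

| Levels | head_j(X) |
|---|---|
| j < u | head_j(Y) |
| u+3 ≤ j < c | START(s) |
| j > max(u,c) | head_j(Z), shifted by φ(Y) |

| Levels | tail_j(X) |
|---|---|
| j < v | tail_j(Z), shifted by φ(Y) |
| v+3 ≤ j < c | END(s+w_c) |
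| j > max(v,c) | tail_j(Y) |

The first row of each table follows from (2) and the proof of Lemma 6.

For the last rows, no occurrence crosses when j > c. If also j > u, all occurrences lie in Z. If instead j > v, they all lie in Y.

Suppose u+3 ≤ j < c. Then Y contains no W_j, and by Lemma 7 the only crossing occurrence is s. So s is the first occurrence in X. The string W_{j+1} also occurs at s. By Lemma 2(a,b), the first j-run ends at s+d_j and the second starts at s+p_{j+1}. This is START(s).

Suppose v+3 ≤ j < c. Then Z contains no W_j, and the only crossing occurrence is s+w_c−w_j. So this is the last occurrence in X. It is the suffix of a copy of W_{j+1}, so the gap before it exceeds p_j. It therefore forms a run by itself. This is END(s+w_c), and the claim is proved.

The head levels not covered by the table belong to {u, u+1, u+2, c}. The uncovered tail levels belong to {v, v+1, v+2, c}. Compute those that lie in [0,K] by Lemma 6.

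Both arrays can now be assembled with O(1) operations from Lemma 3. Finally, φ(X) = φ(Y)φ(Z), and h(X) is found by searching for the last nonempty head entry. ∎

**Remark.** This section never uses the fact that the chain cannot be extended beyond W_K, because Suf and Pre are called only with lengths less than w_K. Nor does it use d_K. So Proposition 9 also holds for any initial part W₀, …, W_κ of the chain, without knowledge of d_κ.

## 6. Preprocessing the pattern

**Proposition 10.** The chain data and the summary of P can be computed in O(mL) time.

*Proof.* Traverse the derivation tree of P from left to right, expanding each binary nonterminal only on its first visit. Call a nonterminal *finished* once that first visit is complete.

The leaves of this traversal give a factorization P = F₁⋯F_r with r ≤ m+1, as in [15]. Each F_i is a letter or an already finished nonterminal. Put Q_i = F₁⋯F_i. For i ≥ 2, we have |F_i| ≤ |Q_{i−1}|.

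We maintain the following invariant. After processing Q_i, we know:

- exactly those chain elements W₀, …, W_κ whose length is at most |Q_i|;
- their chain data, except for P[0..d_κ);
- the summaries of Q_i and of all finished nonterminals.

The summarized strings have length at most |Q_i|, so no later chain element occurs in them. Their summaries therefore remain correct when the chain grows.

The summary of a letter is built directly in O(L) time. This establishes the invariant for Q₁ = W₀. When a binary nonterminal becomes finished, we compute its summary from those of its children by Proposition 9.

When we reach F_i, we compute the summary of Q_i = Q_{i−1}F_i with respect to the known part of the chain. Since Q_i is a prefix of P, it has a second κ-run if and only if W_{κ+1} exists and has length at most |Q_i|.

In that case, head_κ(Q_i) supplies the fingerprints of P[0..d_κ) and of R_{κ+1} = P[0..g_κ). We obtain

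φ(W_{κ+1}) = φ(R_{κ+1})φ(W_κ).

We then increase κ and recompute the summary of Q_i. The summaries of Q_{i−1} and F_i are still valid, because the new chain element is longer than both strings. We repeat until Q_i has only one κ-run, which restores the invariant.

At the end Q_r = P and κ = K, and head_K(P) supplies P[0..d_K). Proposition 9 has been used O(m+K) times, and K = O(log M) = O(m). ∎

## 7. Occurrences and periods

### The mirrored structure

Run the whole construction a second time on the reversed pattern and the reversed text, with x⁻¹ in place of x. Reversing an SLP just exchanges the two sides of every binary rule. For every string S,

H_x(S) = x^(|S|−1) · H_{1/x}(reverse(S)).

The mirrored version of Suf therefore gives an O(L)-time procedure Pre\*(S,b). It either fails or returns φ(S[0..b)), and it does not fail if S[0..b) is a suffix of P.

We can now test in O(L) time whether a given position s is a crossing occurrence of P in YZ. Put a = |Y| − s and b = M − a. Require 1 ≤ a ≤ |Y| and 1 ≤ b ≤ |Z|, and check that both calls succeed and

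Suf(Y,a) · Pre\*(Z,b) = φ(P).  (5)

### The occurrence table

Write W, R, p, d for W_K, R_K, p_K, d_K.

First determine, once, whether P has period p. This is trivially true if p = M. Otherwise it holds exactly when Pre\*(P, M−p) succeeds and equals φ(R)⁻¹φ(P).

Compute the summaries of the text nonterminals bottom-up by Proposition 9. Now consider a rule X → YZ.

Let s be a crossing occurrence of P. Then W also occurs at s. If this copy of W does not cross, then lev(|Y|−s) = K, and the proof of Lemma 4(a) places s in the last K-run of Y. In either case, s belongs to a central K-run of X. Lemma 6 finds these O(1) runs.

Fix one central run, with last element e. Since P contains W at 0, p, …, d, an occurrence of P in this run must satisfy s ≤ e − d. We test s = e − d by (5). The remaining candidates are settled by the following claim.

**Claim.** An element s ≤ e − d − p of the run is an occurrence of P if and only if P has period p.

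*Proof.* At position s, the string X contains V = R^(d/p+1)W. This string has period p and contains W at position d+p. By the definition of d, V is not a prefix of P.

If P occurs at s, then P must therefore be a prefix of V, so P has period p. Conversely, if P has period p, then P and V are both prefixes of RRR⋯. Again P must be a prefix of V, so it occurs at s. ∎

So each central run contributes at most one tested position and one progression. Restrict each progression to the crossing range |Y| − M < s < |Y|.

We obtain O(1) disjoint progressions whose union is the set of crossing occurrences. By Lemma 1(b), this union is a single progression. It is determined by its minimum, maximum and cardinality, which take O(1) time to compute.

Each text rule costs O(L) steps. With Proposition 10, the total is O((n+m)L) steps.

### Periods

Call a ∈ [1,M] a *border length* if P[0..a) is a suffix of P. The periods of P are M and the numbers M − a for border lengths a < M. A given a is a border length exactly when Suf(P,a) and Pre\*(P,a) both succeed and agree. This test takes O(L) time.

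Fix a level i. Let f and e be the endpoints of the last i-run of P, and put S = P[e..M). Suppose a is a border length with lev(a) = i. By the proof of Lemma 4(a), the corresponding suffix is R_iᵗS for some t with 0 ≤ tp_i ≤ e − f. Since it is also a prefix of P, we have tp_i ≤ d_i.

Consider the values of t with tp_i < d_i. For these, P begins with R_iᵗR_iW_i. The string S contains only one occurrence of W_i, whereas R_iW_i contains two. Hence R_iᵗS is a prefix of P if and only if S is a prefix of R_iW_i. This condition does not depend on t.

So a test at t = 0 settles all t with tp_i < d_i and tp_i ≤ e − f. If d_i ≤ e − f, one further test settles tp_i = d_i.

Over all levels, we obtain exactly the border lengths, as a union of at most 2(K+1) progressions. Including preprocessing, this takes O((m+K)L) = O(mL) steps.

## 8. Implementing the arithmetic

It remains to implement the operations in ℚ(x). The exact algorithm has two relevant properties.

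1. It divides only by powers of x and by expressions x^p − 1 or x^(−p) − 1. Here p ≤ M is one of the O(log M) periods in the two chains.
2. Rational functions affect its control flow only through comparisons between fingerprints of two strings of the same length, at most M.

Represent each rational function by an unreduced pair of integer polynomials, its numerator and denominator. Each field operation is then O(1) ring operations, and equality is tested by cross-multiplication. Up to sign, every denominator is a product of powers of x and of the polynomials x^p − 1 above.

The real algorithm stores only the values of these polynomials at a random integer ξ, modulo an integer μ. No modular inverse is needed.

Let B be a power of two that exceeds every letter, a sufficiently large constant, and ((n+m)M)^(γ+3). We can take log B = O(log((n+m)M)). Suppose that μ has O(log B) bits and has a prime factor q > B. Draw ξ uniformly from [0, 2^⌈log₂ μ⌉). Each residue modulo q then has probability at most 2/q.

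The execution of the exact algorithm does not depend on ξ. Consider one of its O((n+m)L) comparisons, between strings S and S′.

- If S = S′, the cross-multiplied equality is an identity in ℤ[x], so it holds modulo μ.
- If S ≠ S′, the cross-multiplied difference is H(S) − H(S′) times the two denominators, up to a power of x. The polynomial H(S) − H(S′) is nonzero modulo q and has degree less than M. The comparison can therefore be wrong only if, modulo q, ξ is a root of this polynomial, of x, or of one of the polynomials x^p − 1.

In total, O((n+m)ML) residues modulo q are bad. If ξ avoids them, the real execution follows the exact one. The error probability is therefore O((n+m)ML/B). By the choice of B, this is at most both ε/2 and ((n+m)M)^(−γ).

To make the time bound hold on erroneous executions too, we stop the algorithm if it exceeds its step bound or attempts an undefined operation.

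If a prime q > B with O(log B) bits is supplied, take μ = q.

Otherwise, let μ be the product of t independent uniform integers from [1, B²], where t = ⌈log₂(2/ε)⌉. An integer in this range has at most one prime factor greater than B. The fraction of them having such a factor is

B⁻² · Σ_{q prime, B < q ≤ B²} ⌊B²/q⌋ = ln 2 + o(1).

This follows from Mertens' estimate Σ_{q≤y} 1/q = ln ln y + const + o(1), and from the fact that there are o(y) primes up to y [3, Ch. XXII]. For large B, the fraction exceeds 1/2. So μ lacks a prime factor greater than B with probability at most 2^(−t) ≤ ε/2. The algorithm does not need to know that factor.

In both cases μ fits in O(1) words, so every step takes constant time. This completes the proofs of Theorems 1 and 2. ∎

## 9. Open questions

The factor log log M comes only from operations on arrays of O(log M) levels. It remains open whether it can be removed, giving O(n+m) time.

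Derandomization is also open. When |T| = |P|, the problem is equality testing for SLPs, so a deterministic version of Theorem 1 would also improve the recompression bound [7] for that problem. See [2] for background on it.

## References

[1] J. R. Driscoll, N. Sarnak, D. D. Sleator, R. E. Tarjan. Making data structures persistent. *J. Comput. Syst. Sci.* 38, 1989.

[2] M. Lohrey. Algorithmics on SLP-compressed strings: a survey. *Groups Complexity Cryptology* 4, 2012.

[3] G. H. Hardy, E. M. Wright. *An Introduction to the Theory of Numbers.* Oxford University Press.

[4] M. Ganardi, P. Gawrychowski. Pattern matching on grammar-compressed strings in linear time. *SODA* 2022. arXiv:2111.05016.

[5] L. Gąsieniec, M. Karpinski, W. Plandowski, W. Rytter. Randomized efficient algorithms for compressed strings: the finger-print approach. *CPM* 1996.

[6] P. Gawrychowski. Tying up the loose ends in fully LZW-compressed pattern matching. *STACS* 2012. arXiv:1109.4034.

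[7] A. Jeż. Faster fully compressed pattern matching by recompression. *ACM Trans. Algorithms* 11(3), Article 20, 2015. arXiv:1111.3244.

[8] R. M. Karp, M. O. Rabin. Efficient randomized pattern-matching algorithms. *IBM J. Res. Dev.* 31, 1987.

[9] M. Karpinski, W. Rytter, A. Shinohara. Pattern-matching for strings with short descriptions. *CPM* 1995.

[10] J. Kellendonk, D. Lenz, J. Savinien. A characterization of subshifts with bounded powers. arXiv:1111.1609.

[11] Y. Lifshits. Solving classical string problems on compressed texts. arXiv:cs/0604058. See also: Processing compressed texts: a tractability border, *CPM* 2007.

[12] M. Lohrey. Compressed subsequence checking is PSPACE-complete. arXiv:2609.14490, 2026.

[13] M. Miyazaki, A. Shinohara, M. Takeda. An improved pattern matching algorithm for strings in terms of straight-line programs. *CPM* 1997.

[14] J. Peltomäki. Introducing privileged words: privileged complexity of Sturmian words. arXiv:1210.3146.

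[15] W. Rytter. Application of Lempel–Ziv factorization to the approximation of grammar-based compression. *Theor. Comput. Sci.* 302, 2003.
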